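\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\ind}{\mathbf 1}
\newcommand{\les}{\lesssim}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\sH}{\mathsf H}
\newcommand{\sS}{\mathsf S}
\newcommand{\vs}{\mathsf s}
\newcommand{\vt}{\mathsf t}
\newcommand{\op}{\mathrm{op}}
\newcommand{\nin}{n_{\mathrm{in}}}
\newcommand{\Gb}{G^{\mathrm{free}}}

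\begin{document}

\title[Five-wave kinetic limit for generalized ILW]{The five-wave kinetic limit of a truncated generalized intermediate long wave equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Gaussian random waves far from statistical equilibrium for the renormalized quartic intermediate long wave equation on a large circle, truncated to a fixed frequency band. For a range of weakly nonlinear scaling laws, we prove that the expected energy spectrum converges to the solution of the nonlinear five-wave kinetic equation, on the full lifespan of that solution. Earlier derivations in one space dimension stop at a fractional power of the kinetic time. The convergence is uniform in the depth, including the Korteweg--de Vries and Benjamin--Ono endpoints. As a consequence, among the Gaussian spectra underlying the generalized Gibbs measures of the integrable equation, only those of white noise and of the Gibbs measure persist once the band contains a five-wave resonance.
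\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Generalized intermediate long wave equation}

The intermediate long wave equation (ILW)
\[
\partial_t u-\mathcal G_\delta\partial_x^2u=\partial_x(u^2),\qquad
\widehat{\mathcal G_\delta}(k)=-i\Big(\coth(\delta k)-\frac1{\delta k}\Big),
\]
models internal waves in a fluid of depth $\delta$. It connects the Korteweg--de Vries equation (KdV, $\delta=0$) to the Benjamin--Ono equation (BO, $\delta=\infty$). Chapouto, Li, and Oh \cite{CLO} used its complete integrability to build an infinite family of invariant generalized Gibbs measures, and followed them to both endpoints. The Gibbs measure itself was treated by Li, Oh, and Zheng \cite{LOZ}, who also considered generalized equations with a higher Wick power in place of $u^2$.

These works concern states that are already in equilibrium. We ask how a state out of equilibrium evolves when integrability is broken, and which of the equilibria survive. The ILW dispersion has no non-trivial three-wave or four-wave resonances, and for ILW itself the five-wave amplitude vanishes on the resonant set \cite{ZOOC}. The first power that exchanges energy resonantly at leading order is therefore $u^4$.

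Let $\T_L=\R/(2\pi L\Z)$ with $L\gg1$. Fix $0<k_-<k_+$, and set
\[
B=\{k\in\R: k_-\le|k|\le k_+\},\qquad \Lambda=B\cap L^{-1}\Z .
\]
With $\mathbf P$ the projection onto frequencies in $\Lambda$, we consider
\begin{equation}\label{gILW}
\partial_tu-(1+\delta^{-1})\mathcal G_\delta\partial_x^2u=\lambda\,\partial_x\mathbf P(:\!u^4\!:),\qquad
u=L^{-\frac12}\sum_{k\in\Lambda}u_ke^{ikx},\quad u_{-k}=\overline{u_k}.
\end{equation}
The factor $1+\delta^{-1}$ can be scaled away. We include it so that the dispersion relation
\[
\omega(k)=(1+\delta^{-1})\big(k^2\coth(\delta k)-\delta^{-1}k\big)
\]
extends to $\omega(k)=k^3/3$ at $\delta=0$ and to $\omega(k)=k|k|$ at $\delta=\infty$. The renormalization $:\!u^4\!:$ removes all pairings. Precisely, \eqref{gILW} means
\begin{equation}\label{gILW2}
\partial_tu_k=i\omega(k)u_k+i\lambda kL^{-\frac32}\sum\nolimits^*_{k_1+\dots+k_4=k}u_{k_1}u_{k_2}u_{k_3}u_{k_4},
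\end{equation}
where $\sum^*$ runs over $k_j\in\Lambda$ such that no two of $k_0:=-k,k_1,\dots,k_4$ form a \emph{pair}, that is, add up to zero. This system is Hamiltonian and conserves $\sum|u_k|^2$, so its solutions are global. We take
\begin{equation}\label{data}
u_k(0)=\sqrt{\nin(k)}\,g_k,
\end{equation}
where $\nin$ is a positive, even, Lipschitz function on $B$, the $g_k$ with $k>0$ are independent complex Gaussians with $\E|g_k|^2=1$, and $g_{-k}=\overline{g_k}$.

\subsection{The kinetic limit}

Write $k_4=k-k_1-k_2-k_3$ and $\Omega=\sum_{j=0}^4\omega(k_j)$. Wave turbulence theory predicts that, on the kinetic time scale $T_{\rm kin}=\lambda^{-2}$, the spectrum $\E|u_k|^2$ follows the five-wave kinetic equation
\begin{equation}\label{WKE}
\partial_sn(k)=\cK(n)(k):=48\pi k_0\int_{k_1,\dots,k_4\in B}\boldsymbol\delta(\Omega)\sum_{j=0}^4k_j\prod_{i\ne j}n(k_i)\,dk_1dk_2dk_3
\end{equation}
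with $n|_{s=0}=\nin$. Here $\boldsymbol\delta$ is the Dirac mass. Equation \eqref{WKE} has a unique positive Lipschitz solution, which continues as long as it stays bounded (Section \ref{SEC:kin}). Our main result proves the prediction throughout this lifespan.

\begin{theorem}[kinetic limit]\label{THM:1}
There exists $\kappa_0=\kappa_0(B)>0$ with the following property. Fix $0<\kappa\le\kappa_0$, $\nin$ as above, and $s_*,n_*>0$, and let $\lambda^{-2}=L^{1+\kappa}$. Then there are $C,c>0$ such that the solution of \eqref{gILW2}--\eqref{data} satisfies
\[
\sup_{0\le s\le s_*}\ \sup_{k\in\Lambda}\Big|\E|u_k(s\lambda^{-2})|^2-n(s,k)\Big|\le CL^{-c}
\]
for all $L\ge C$ and every $\delta\in[0,\infty]$ for which the solution $n$ of \eqref{WKE} exists on $[0,s_*]$ and is bounded there by $n_*$.
\end{theorem}

No smallness is required of $s_*$ or $\nin$, and the dynamics has neither noise nor dissipation.

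In higher dimensions, Lukkarinen and Spohn \cite{LS} reached the kinetic time for equilibrium correlations of a lattice Schr\"odinger equation. Deng and Hani derived the nonlinear kinetic equation from the cubic Schr\"odinger equation in dimension $d\ge3$, first for short kinetic times \cite{DH1,DH2} and then on the full lifespan \cite{DH3}. For multidimensional KdV-type equations with noise or dissipation, see \cite{ST,Ma}.

In one dimension the counting estimates behind these works deteriorate. Vassilev \cite{Vas} reached times almost $T_{\rm kin}^{5/8}$ for the Majda--McLaughlin--Tabak model. Wu \cite{Wu} did the same for a reduced Fermi--Pasta--Ulam--Tsingou chain, and Vassilev and Wu \cite{VW} reached the exponent $2/3$ for the full chain; see also \cite{Lu} and the survey \cite{GLM}. To our knowledge, the literature contains no derivation of a nonlinear wave kinetic equation from a one-dimensional Hamiltonian system at the kinetic time. Five-wave kinetic equations arise formally also for deep-water gravity waves \cite{DLZ}.

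\begin{remark}
The theorem has three restrictions, and the proof uses each of them: the band $B$ is bounded and avoids the origin, the pairings are removed, and $T_{\rm kin}$ exceeds $L$ by a small power. We make no claim about the untruncated equation. Apart from terms with two or more pairs, $:\!u^4\!:$ agrees with $u^4-6\jb{u^2}u^2-4\jb{u^3}u$, where the brackets denote spatial averages.
\end{remark}

\subsection{Depth limits and statistical equilibria}

A \emph{resonant quintuple} is a solution of $\sum_{j=0}^4k_j=\sum_{j=0}^4\omega(k_j)=0$. By the intermediate value theorem there is one of the form $(p,p,-q,-q,2q-2p)$ with $0<q<2p/3$. Hence every sufficiently wide band contains one.

\begin{theorem}\label{THM:2}
Let $\kappa$, $\lambda$, and $\nin$ be as in Theorem \ref{THM:1}, and let $L\to\infty$.

\smallskip\noindent
{\rm(i)} Suppose that $\delta=\delta_L$ tends to $\delta_*\in[0,\infty]$, at any rate. Then $\E|u_k(s\lambda^{-2})|^2$ converges to the solution of \eqref{WKE} with depth $\delta_*$, uniformly in $k$ and locally uniformly on its lifespan.

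\smallskip\noindent
{\rm(ii)} Fix $\delta$. Suppose that the interior of $B$ contains a resonant quintuple and that $\nin$ is real analytic on $B$. If
\begin{equation}\label{RJ}
1/\nin(k)=\mu_0+\mu_1\,\omega(k)/k
\end{equation}
for some constants $\mu_0,\mu_1$, then the limiting spectrum equals $\nin$ for all $s\geq 0$. Otherwise, for every $s>0$ in the lifespan,
\[
\lim_{L\to\infty}\frac1L\sum_{k\in\Lambda}\log\frac{\E|u_k(s\lambda^{-2})|^2}{\E|u_k(0)|^2}>0 .
\]
\end{theorem}

Thus the kinetic limit commutes with the deep-water and shallow-water limits. For $0<\delta\le\infty$, the base Gaussian measure that \cite{CLO} attaches to the $H^{j/2}$-level conservation law has an inverse spectrum which is analytic for $k>0$ and grows like $k^j$. It satisfies \eqref{RJ} exactly when $j=0$ or $j=1$. Under the hypotheses of (ii), the spectra with $j\ge2$ therefore change by an amount of order one, with increasing entropy, within a kinetic time.

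\subsection{Strategy of the proof}

As in \cite{DH1}, we build an approximate solution from an expansion of order $\log L$ and then control the linearized equation around it. Three points are different.

\begin{itemize}
\item Everything is reduced to the covariance of two solutions with the same data and different coupling constants. The bound on the linearized flow follows from it, by the degree bound for Gaussian polynomials and by symplecticity.

\item We never restart the expansion at a positive time. Instead we re-expand in a conformal variable for the coupling constant, a classical summation device.

\item We expand the covariance in skeleton graphs, following Wyld \cite{Wyld} and Martin, Siggia, and Rose \cite{MSR}. A single graph, the melon, produces \eqref{WKE}. Every other graph is bounded by ordering its vertices and composing operators. The main combinatorial result, Proposition \ref{PROP:order}, finds an ordering whose gain is proportional to the size of the graph, once certain chains are contracted.
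\end{itemize}

The operator norms are of the kind used in the theory of random tensors \cite{DNY}, and our chains correspond to the ladders of \cite{DH1,DH2}. The orderings start from the $st$-numberings of \cite{LEC}. Melonic dominance was studied for resonant systems with random couplings in \cite{DELRV}.

\subsection{Organization of the paper}

Section \ref{SEC:pre} contains the counting estimates. Section \ref{SEC:kin} studies the kinetic equation and deduces Theorem \ref{THM:2} from Theorem \ref{THM:1}. Section \ref{SEC:skel} reduces Theorem \ref{THM:1} to an estimate on the self-energy, which is proved in Sections \ref{SEC:vert}--\ref{SEC:mel}.

\section{Preliminaries}\label{SEC:pre}

\subsection{Notations}

Implicit constants never depend on $L$ or $\delta$, and $L$ is always large. From now on $\jb x=(1+x^2)^{1/2}$. Set $B^+=\{k_-/2\le|k|\le2k_+\}$ and $\beta=9/10$. The spaces $C^\beta$ and $\mathrm{Lip}$ consist of H\"older and Lipschitz functions on $B$, extended by zero.

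The function $\omega$ is odd and continuous, it is real analytic off the origin, and $\omega''>0$ on $(0,\infty)$. The last property holds because $x\coth x$ is increasing and convex there. In particular, $\omega'(k)=\omega'(k')$ if and only if $|k|=|k'|$. The map $\delta\mapsto\omega$ is continuous from $[0,\infty]$ to $C^\infty(\R\setminus\{0\})$. All compactness arguments below include the parameter $\delta$.

\subsection{Two-wave and three-wave estimates}

\begin{lemma}\label{LEM:few}
Let all frequencies $k_j$ lie in $B^+$, and also in $L^{-1}\Z$ when they are counted. The following hold uniformly in $K,E\in\R$ and $h>0$.

\smallskip\noindent
{\rm(i)} There is $c_0>0$ such that $|k_1+k_2+k_3|\le c_0$ implies $|\sum_{j=1}^3\omega(k_j)|\ge c_0$.

\smallskip\noindent
{\rm(ii)} $L^{-1}\#\{k_1+k_2=K:|\sum_{j=1}^2\omega(k_j)-E|\le h\}\les h^{1/2}+h/|K|+L^{-1}$.

\smallskip\noindent
{\rm(iii)} $L^{-2}\#\{k_1+k_2+k_3=K:|\sum_{j=1}^3\omega(k_j)-E|\le h\}\les(h+L^{-1})\log L$.

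\smallskip\noindent
{\rm(iv)} For $|t|\le L^{1.01}$ and all $x$, $\ \big|L^{-1}\sum_{k\in\Lambda}a(k)e^{i(kx+t\omega(k))}\big|\les\jb t^{-2/5}\|a\|_{C^\beta}$.
\end{lemma}

\begin{proof}
Part (i) follows from strict superadditivity of $\omega$ on $(0,\infty)$ and compactness.

For (ii), consider $\omega(k_1)+\omega(K-k_1)$. If $k_1k_2>0$, its second derivative is bounded away from zero. If $k_1k_2<0$, its first derivative has size $\gtrsim\big||k_1|-|k_2|\big|=|K|$.

In (iii), the critical points in $(k_1,k_2)$ satisfy $|k_1|=|k_2|=|k_3|$. There the Hessian determinant is $3\omega''(k_1)^2$ or $-\omega''(k_1)^2$. By the Morse lemma, the set in question has area $\les h\log(2+1/h)$. Thickening the lattice points to squares replaces $h$ by $h+O(L^{-1})$.

For (iv), let $|t|\ge1$. When $a$ is the indicator of an interval, van der Corput's second derivative test \cite[Theorem 2.2]{GK} gives the bound $|t|^{-1/2}+|t|^{1/2}L^{-1}\les\Delta:=|t|^{-0.49}$. A function of $C^\beta$-norm one is within $O(\Delta^\beta)$ of a step function of total variation $O(\Delta^{\beta-1})$. This gives the bound $\Delta^\beta\le|t|^{-2/5}$.
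\end{proof}

\subsection{Five-wave estimates}

\begin{lemma}\label{LEM:geo}
There is $E_0>0$ such that the following hold on the set where $k\in B$, $k_1,\dots,k_4\in B^+$, and $|\Omega|\le2E_0$. There is no pair. For fixed $k$ and $k_1$, the gradient of $\Omega$ in $(k_2,k_3)$ is bounded away from zero, and the level curves of $\Omega$ contain no line segment.
\end{lemma}

\begin{proof}
If there is a pair, Lemma \ref{LEM:few}(i) applied to the other three frequencies gives $|\Omega|\ge c_0$. If there is no pair and the gradient vanishes, then $k_2=k_3=k_4=q$, say with $q>0$. The function $\omega(x)+\omega(3q-x)$ is minimal at $x=3q/2$. Hence $\omega(k)+\omega(-k_1)\ge2\omega(3q/2)>3\omega(q)$, so $\Omega\ne0$. Compactness gives $E_0$.

Suppose that $\sum_{j=2}^4\omega(k_j+\ell_jy)$ is constant for small $y$, where $\ell\ne0$ and $\sum\ell_j=0$. If $\delta=0$, then $0=\sum\ell_j^3=3\ell_2\ell_3\ell_4$. If $\delta=\infty$, differentiating twice gives $\sum\pm\ell_j^2=0$ for some signs. If $0<\delta<\infty$, the identity extends to all $y$, and letting $y\to\infty$ gives a relation of the same form. Together with $\sum\ell_j=0$, such a relation again forces $\ell_2\ell_3\ell_4=0$. Say $\ell_2=0$. Then $\omega'(k_3+y)=\omega'(k_4-y)$ for small $y$, so $k_3+k_4=0$, which is excluded.
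\end{proof}

For $a=(a_1,\dots,a_4)$, write $a(\mathbf k)=\prod_{j=1}^4a_j(k_j)$ and $d\mathbf k=dk_1dk_2dk_3$. For $|E|\le E_0$, let $\rho(k,E)=\int\boldsymbol\delta(\Omega-E)a(\mathbf k)d\mathbf k$. Define
\[
\cD_0[a](k)=\pi\rho(k,0),\qquad \cD[a](k)=\lim_{\varepsilon\downarrow0}\int\frac{a(\mathbf k)\,d\mathbf k}{\varepsilon-i\Omega},\qquad
\mathcal F_t[a](k)=\int_0^tL^{-3}\sum\nolimits^*e^{it'\Omega}a(\mathbf k)\,dt'.
\]

\begin{lemma}\label{LEM:five}
{\rm(i)} For $Y=C^\beta$, $\mathrm{Lip}$, or $L^\infty$,
\begin{equation}\label{tame}
\|\cD_0[a]\|_Y\les\sum_j\|a_j\|_Y\prod_{i\ne j}\|a_i\|_{L^\infty}.
\end{equation}
Moreover, $\cD$ is bounded from $\mathrm{Lip}^4$ to $C^\beta$, and $\cD_0:\mathrm{Lip}^4\to L^\infty$ is norm continuous in $\delta$.

\smallskip\noindent
There is $c_1=c_1(B)\in(0,\frac1{200}]$ such that the following hold for $k\in\Lambda$.

\smallskip\noindent
{\rm(ii)} If $k_1\in\Lambda$, $|E|\le E_0/2$, and $h\ge L^{-1-c_1}$, then
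\[
L^{-2}\#\{(k_2,k_3,k_4)\in\Lambda^3:k_2+k_3+k_4=k-k_1,\ |\Omega-E|\le h\}\les h .
\]

\noindent
{\rm(iii)} If $0\le t\le L^{1+c_1}$, then $|\mathcal F_t[a](k)-\cD[a](k)|\les\jb t^{-c_1}\prod_j\|a_j\|_{C^\beta}$.
\end{lemma}

\begin{proof}
(i) By Lemma \ref{LEM:geo}, the surfaces $\{\Omega=E\}$ have local parametrizations that are smooth in $(k,E)$ and continuous in $\delta$, and no $k_j$ has a critical point on them. Suppose that the parametrization moves by $O(h)$. Then $a(\mathbf k)$ changes according to the moduli of continuity of the $a_j$, except where some $k_j$ is within $O(h)$ of $\partial B$. That set has area $O(h)$. This proves \eqref{tame} for $\rho$, jointly in $(k,E)$, as well as the continuity in $\delta$.

Let $\zeta\in C_c^\infty(-E_0,E_0)$ be even and equal to $1$ near $0$. Then
\begin{equation}\label{Dsplit}
\cD[a]=\pi\rho(k,0)+i\int\zeta(E)\frac{\rho(k,E)-\rho(k,0)}E\,dE+i\int\frac{1-\zeta(\Omega)}\Omega a(\mathbf k)\,d\mathbf k .
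\end{equation}
For Lipschitz $a_j$, this has modulus of continuity $O(h\log(1/h))$ in $k$.

\smallskip
(ii) We treat two cases together: $d=2$, with variables $(k_2,k_3)$ and $k_1$ fixed, and $d=3$, with variables $(k_1,k_2,k_3)$. The level sets of $\Omega$ with $|E|\le 2E_0$ are analytic hypersurfaces in $\R^d$ containing no open piece of a hyperplane. For $d=3$ this holds because such a piece would contain a segment with $k_1$ constant. Hence they have finite type, and by compactness the type is at most some $r_*$. By \cite[Chapter VIII, \S\S2.2 and 3.2]{Stein}, the Fourier transform of $\chi\,\boldsymbol\delta(\Omega-E)$ is $O(|\xi|^{-1/r_*}\|\chi\|_{C^1})$, for $\chi$ supported where all $k_j\in B^+$.

Let $h_0=L^{-1/(8r_*)}$, and suppose that $\chi\ge0$ has derivatives of each order $l$ bounded by $O(h_0^{-l})$. We claim that, for intervals $J\subset[-E_0,E_0]$ with $|J|\le L^{-1}$,
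\begin{equation}\label{Poisson}
L^{-d}\sum\chi\,\ind_J(\Omega)=\int\chi\,\ind_J(\Omega)+O(h_0/L).
\end{equation}
Bound $\ind_J$ above and below by functions that are smooth at scale $h_0/L$, and apply Poisson summation. The zero mode gives the right side of \eqref{Poisson}. The modes $\xi\in2\pi L\Z^d$ with $|\xi|>Lh_0^{-2}$ are negligible, by integration by parts. There are $O(h_0^{-6})$ other modes, each of size $O(L^{-1}h_0^{-1}L^{-1/r_*})$. This proves \eqref{Poisson}. Taking $d=2$ and a fixed cutoff $\chi$, and subdividing into intervals $J$, gives (ii) for $h\le E_0/2$. For larger $h$ it is trivial.

\smallskip
(iii) We may assume that $a_j\ge0$ and $\|a_j\|_{C^\beta}\le1$. There are $O(L^2)$ terms with a pair, and they have $|\Omega|\ge c_0$. Restoring them changes $\mathcal F_t$ by $O(L^{-1})$.

Mollify each $a_j$ at scale $h_0$ and use \eqref{Poisson} with $d=3$. The mollification changes $a(\mathbf k)$ by $O(h_0^\beta)$ unless some $k_j$ is within $h_0$ of $\partial B$. Applying Lemma \ref{LEM:few}(iii) with one frequency fixed, we obtain
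\begin{equation}\label{disc}
L^{-3}\sum a(\mathbf k)\ind_J(\Omega)=\int_J\rho(k,E)\,dE+O(h_0^{1/2}/L).
\end{equation}
Let $\phi_t(E)=\zeta(E)(e^{itE}-1)/(iE)$. By \eqref{disc} and summation by parts on each $J$, the sum $L^{-3}\sum a(\mathbf k)\phi_t(\Omega)$ equals $\int\rho\,\phi_t\,dE$ up to an error
\[
\les h_0^{1/2}L^{-1}\big(L\|\phi_t\|_{L^1}+\|\phi_t'\|_{L^1}\big)\les h_0^{1/2}(1+t/L)\log L .
\]
This is $O(\jb t^{-c_1})$ for small $c_1$. Since $\rho$ is $\beta$-H\"older in $E$, the integral $\int\rho\,\phi_t$ equals the first two terms of \eqref{Dsplit} up to $O(\jb t^{-\beta/2})$.

It remains to treat $(1-\zeta(\Omega))(e^{it\Omega}-1)/(i\Omega)$. The part without $e^{it\Omega}$ is a Riemann sum for the last term of \eqref{Dsplit}, with error $O(L^{-\beta})$. By Fourier inversion in $\Omega$, the other part is a rapidly convergent average, over $t'$ near $t$, of
\[
L^{-3}\sum e^{it'\Omega}a(\mathbf k)=\frac{e^{-it'\omega(k)}}{2\pi}\int_{\T_L}e^{-ikx}\prod_{j=1}^4\Big(L^{-1}\sum_{k'}a_j(k')e^{i(k'x+t'\omega(k'))}\Big)dx .
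\]
Bound two factors in $L^2$ and two by Lemma \ref{LEM:few}(iv). This gives $O(\jb t^{-4/5})$.
\end{proof}

We set $\kappa_0=c_1/100$.

\section{The kinetic equation}\label{SEC:kin}

\subsection{Entropy and depth limits}

For even $n$, we have $\cK(n)(k)=\Pi[n](k)-\big(\Gamma[n](k)+\Gamma[n](-k)\big)n(k)$, where
\begin{equation}\label{PiGa}
\Pi[n](k)=48k^2\,\cD_0[n,n,n,n](k),\qquad \Gamma[n](k)=96k\,\cD[\mathrm{id},n,n,n](k),
\end{equation}
and $\mathrm{id}(k)=k\ind_B(k)$. The principal values cancel in $\Gamma[n](k)+\Gamma[n](-k)$. By \eqref{tame}, \eqref{WKE} is a polynomial differential equation in the space of even Lipschitz functions, and its solution continues while it stays bounded. Since $\Pi$ preserves non-negativity, the solution stays positive.

\begin{proof}[Proof of Theorem \ref{THM:2}, assuming Theorem \ref{THM:1}]
By Lemma \ref{LEM:five}(i) and Gronwall's inequality in $L^\infty$, the solution of \eqref{WKE} depends continuously on $\delta$. This gives (i).

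For (ii), let $\varphi(k)=k/n(k)$. Symmetrizing \eqref{WKE} gives
\[
\frac d{ds}\int_B\log n\,dk=\frac{48\pi}5\int\boldsymbol\delta(\Omega)\Big(\sum_{j=0}^4\varphi(k_j)\Big)^2\prod_{j=0}^4n(k_j)\,d\mathbf k\,dk\ge0 .
\]
If \eqref{RJ} holds, then $\cK(\nin)=0$. It suffices to show, conversely, that \eqref{RJ} holds whenever the right side vanishes at $s=0$.

In that case $\sum\varphi(k_j)=0$ on the resonant manifold near the given quintuple. Five numbers with sum zero cannot have the same non-zero modulus. So two of the $\omega'(k_j)$ differ, and the other three frequencies, say $k_0,k_1,k_2$, are local coordinates. Lagrange multipliers give $\varphi'(k_j)=\mu_0+\mu_1\omega'(k_j)$ for all $j$, with $\mu_0,\mu_1$ depending on the point. Fix $k_1,k_2$ with $|k_1|\ne|k_2|$. This fixes $\mu_0,\mu_1$, while $k_0$ still varies over an interval. By analyticity and oddness, $\varphi=\mu_0k+\mu_1\omega+\mu_2\operatorname{sgn}k$ on $B$. A sum of five signs is not zero, so $\mu_2=0$.
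\end{proof}

\subsection{Two coupling constants}

Set
\[
\theta_*=\sqrt{s_*},\qquad T=s_*\lambda^{-2}\sim L^{1+\kappa}.
\]
We use the time variable $\tau=t/T\in[0,1]$. For parameters $\theta_1,\theta_2$ and indices $\alpha,\alpha'\in\{1,2\}$, consider
\begin{equation}\label{rep}
\begin{aligned}
\partial_\tau n_{\alpha\alpha'}(k)&=\theta_\alpha\theta_{\alpha'}\Pi[n_{\alpha\alpha'}](k)-\big(\gamma_\alpha(k)+\gamma_{\alpha'}(-k)\big)n_{\alpha\alpha'}(k),\\
\gamma_\alpha&=\theta_\alpha^2\,\Gamma[n_{\alpha\alpha}],\qquad n_{\alpha\alpha'}|_{\tau=0}=\nin .
\end{aligned}
\end{equation}

\begin{lemma}\label{LEM:rep}
There is an open rectangle $U\supset[0,\theta_*]$, symmetric about the real axis, such that $n_{\alpha\alpha'}$ and $\gamma_\alpha$ are bounded holomorphic functions of $(\theta_1,\theta_2)\in U^2$ with values in $C^1([0,1];C^\beta)$. At $\theta_1=\theta_2=\theta_*$ we have $n_{12}(\tau)=n(s_*\tau)$.
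\end{lemma}

\begin{proof}
First let $\theta_\alpha\in[0,\theta_*]$. The diagonal equations are closed in $\mathrm{Lip}$, and $n_{\alpha\alpha}(\tau)=n(\theta_\alpha^2\tau)$. Hence $\gamma_\alpha$ is bounded in $C^\beta$, and $\gamma_\alpha(-k)=\overline{\gamma_\alpha(k)}$.

Regard $\gamma_1,\gamma_2$ as given. If the matrix $(n_{\alpha\alpha'}(k))$ is positive semidefinite for every $k$, then so is $(\theta_\alpha\theta_{\alpha'}\Pi[n_{\alpha\alpha'}](k))$, by the Schur product theorem. Picard iteration of the Duhamel formula therefore shows that \eqref{rep} preserves this property. Thus $|n_{12}|^2\le n_{11}n_{22}\le n_*^2$, and \eqref{tame} bounds $n_{12}$ and $n_{21}$ in $C^\beta$ on $[0,1]$.

The extension to $U^2$ follows from holomorphic dependence on parameters for differential equations in Banach spaces. The last claim follows from uniqueness.
\end{proof}

Take a Riemann map of the unit disc onto $U$ and dilate its variable slightly. This gives a function $\psi$ with values in $U$, holomorphic on a disc of radius greater than one and with real Taylor coefficients, such that
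\begin{equation}\label{psi}
\psi(0)=0,\qquad\psi(z_*)=\theta_*\quad\text{for some }z_*\in(0,1).
\end{equation}
From now on $\theta_\alpha=\psi(z_\alpha)$.

\section{Skeleton expansion}\label{SEC:skel}

\subsection{The Dyson equation}

The function $v_k(\tau)=e^{-iT\tau\omega(k)}u_k(T\tau)$ solves
\begin{equation}\label{veq}
\partial_\tau v=\theta\,\cN(\tau,v),\qquad \cN_k(\tau,v)=ik\sqrt T\,L^{-\frac32}\sum\nolimits^*e^{iT\tau\Omega}v_{k_1}v_{k_2}v_{k_3}v_{k_4},
\end{equation}
with $\theta=\theta_*$. Let $\sum_jz^jv^{(j)}$ be the formal power series solution of \eqref{veq} with $\theta=\psi(z)$ and data \eqref{data}. Each $v^{(j)}$ is a polynomial of degree at most $3j+1$ in $v(0)$.

A \emph{label} is $X=(\alpha,\sigma,k,\tau)$, where $\alpha\in\{1,2\}$, $\sigma\in\{\text{stem},\text{branch}\}$, $k\in\Lambda$, and $\tau\in[0,1]$. Consider the kernel
\[
-i\theta_\alpha k_0\sqrt T\,L^{-\frac32}\ \ind_{k_0+\dots+k_4=0}\ \ind_{\text{no pair}}\ e^{iT\tau\sum_j\omega(k_j)}
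\]
on five labels with a common $\alpha$ and a common time $\tau$, where $X_0$ is a stem and the others are branches. The \emph{vertex} $V$ is the sum of this kernel over all permutations of the five labels.

A \emph{propagator} is a symmetric kernel in two labels, supported on $k+k'=0$. We write $G(k)$ for its block with first frequency $k$, which is a $4\times4$ matrix of kernels in $(\tau,\tau')$. The free propagator $\Gb$ has the components
\[
\text{branch--branch: }\nin(k),\qquad\text{branch--stem: }\ind_{\alpha=\alpha'}\ind_{\tau>\tau'},\qquad\text{stem--stem: }0 .
\]

Let $G$ be the sum over all connected graphs with five-valent vertices and two labelled external ends. Each graph carries $V$ on its vertices and $\Gb$ on its edges, is integrated over the internal labels, and is divided by its number of automorphisms. This is a formal power series in $(z_1,z_2)$.

Time increases when we leave a vertex along its stem. Thus the stems of a contributing graph form trees rooted at the external branch ends, and these are the trees of the Duhamel expansion. By Wick's theorem, the branch--branch component of $G$ is
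\begin{equation}\label{cov}
C_{\alpha\alpha'}(k;\tau,\tau')=\sum_{i,j}z_\alpha^iz_{\alpha'}^j\,\E\big[v_k^{(i)}(\tau)\overline{v_k^{(j)}(\tau')}\big].
\end{equation}
For the same reason $G$ is \emph{causal}: its stem--stem component vanishes, and its branch--stem component $\ind_{\alpha=\alpha'}R_\alpha$ is supported in $\tau>\tau'$.

A graph with a bridge that does not separate the external ends vanishes, since the bridge has frequency $0\notin\Lambda$. Cut every other graph at its bridges, and in each piece collapse the maximal subgraphs attached by two edges. This is the standard skeleton decomposition \cite{Wyld,MSR}, and it gives the identity of formal series
\begin{equation}\label{Dyson}
G=\Gb+\Gb\Sigma G,\qquad\Sigma=\sum_{\mathfrak g}\Sigma_{\mathfrak g}[G].
\end{equation}
Here $\mathfrak g$ runs over \emph{skeleton graphs}: graphs with two external legs, at vertices $\vs$ and $\vt$, which become $3$-edge-connected when these legs are joined. The term $\Sigma_{\mathfrak g}[G]$ has $G$ on every internal edge and a combinatorial weight at most $1$. If $\vs=\vt$, or if $\mathfrak g$ has a loop, some vertex carries a pair and the term vanishes. We discard these graphs.

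The only skeleton graph with two vertices is the \emph{melon}, in which $\vs$ and $\vt$ are joined by four edges. Write $\cM[G]=\cM[G,G,G,G]$ for its value. With first label $-k$, its components are
\begin{equation}\label{melon}
\begin{aligned}
\text{stem--stem: }&\quad24\,\theta_\alpha\theta_{\alpha'}k^2\,TL^{-3}\sum\nolimits^*e^{iT(\tau-\tau')\Omega}\prod_{j=1}^4C_{\alpha\alpha'}(k_j;\tau,\tau'),\\
\text{stem--branch: }&\quad-96\,\theta_\alpha^2k\,TL^{-3}\sum\nolimits^*e^{iT(\tau-\tau')\Omega}\,k_1R_\alpha(k_1;\tau,\tau')\prod_{j=2}^4C_{\alpha\alpha}(k_j;\tau,\tau'),
\end{aligned}
\end{equation}
the second for $\alpha=\alpha'$ only. The branch--branch component vanishes by causality.

Their expected limits are, respectively,
\[
\theta_\alpha\theta_{\alpha'}\Pi[n_{\alpha\alpha'}(\tau)](k)\,\boldsymbol\delta(\tau-\tau')\qquad\text{and}\qquad-\gamma_\alpha(\tau,k)\,\boldsymbol\delta(\tau-\tau').
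\]
Let $\Sigma^0$ be the symmetric kernel with these components. By \eqref{rep}, the equation $G^0=\Gb+\Gb\Sigma^0G^0$ is solved by the causal propagator which, for $\tau>\tau'$, has components
\[
R^0_\alpha(k;\tau,\tau')=\exp\Big(-\int_{\tau'}^\tau\gamma_\alpha(y,k)\,dy\Big),\qquad C^0_{\alpha\alpha'}(k;\tau,\tau')=R^0_\alpha(k;\tau,\tau')\,n_{\alpha\alpha'}(\tau',k).
\]
Set $G^1=G-G^0$ and $\Sigma^1=\Sigma-\Sigma^0$. Then
\begin{equation}\label{G1}
G^1=G^0\Sigma^1G=G^0(\Sigma^1+\Sigma^1G\Sigma^1)G^0 .
\end{equation}

\subsection{The main estimate}

Section \ref{SEC:ord} produces a number $\nu_0\in(0,\kappa]$ depending only on $\kappa$. We set
\[
\nu=\nu_0/2,\qquad\eta=\nu/100,\qquad b=\tfrac12-\eta .
\]
Let $H^b=H^b(0,1)$ and let $H^{-b}$ be its dual. Since $b<\frac12$, the $H^b$-norm is equivalent to that of the extension by zero, and also to the periodic one. Functions of bounded variation belong to $H^b$, and $H^b\subset L^4$. Define
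\begin{gather*}
\|G\|_\op=\sup_k\|G(k)\|_{H^{-b}\to H^b},\\
\|\Sigma\|_b=\sup_k\|\Sigma(k)\|_{H^b\to H^{-b}},\qquad\|\Sigma\|_0=\sup_k\|\Sigma(k)\|_{L^2\to L^2},
\end{gather*}
and let $\|G\|_\infty$ be the supremum of the kernel.

The norm of a series $\sum f_{ij}z_1^iz_2^j$ \emph{up to degree $m$} means $\sum_{i+j\le m}\|f_{ij}\|$. Every multilinear estimate carries over to these norms, with the same constant. Our constants are independent of $m$.

By Lemma \ref{LEM:rep} and Cauchy's estimates, $\theta_\alpha$ has bounded norm. So does $G^0$, as a $C^1$ function with values in $C^\beta$ on each of the triangles $\tau\ge\tau'$ and $\tau\le\tau'$. Such a kernel and its transpose map $L^2$ to $H^1(0,1)$. By duality and interpolation,
\begin{equation}\label{G0}
\|G^0\|_\op+\sup_{k,\tau}\|G^0(k;\tau,\cdot)\|_{H^b}\les1 .
\end{equation}

\begin{proposition}\label{PROP:main}
Fix $C_0>0$. For $L$ large and $m\le C_0\log L$, up to degree $m$,
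\begin{equation}\label{boot}
\|\Sigma^1\|_b\le T^{-\nu},\qquad\|\Sigma\|_0\le T^{2\kappa}.
\end{equation}
\end{proposition}

The next lemma is used both to apply Proposition \ref{PROP:main} and to prove it. A hat denotes Fourier coefficients on $[0,1]^2$, with $E,E'\in2\pi\Z$.

\begin{lemma}\label{LEM:G}
If \eqref{boot} holds up to degree $m$, then, up to degree $m$,
\begin{gather}
\|G\|_\op\les1,\qquad\|G^1\|_\op+\|G^1\|_\infty\les T^{-\nu},\label{Gop}\\
\sup_k|\widehat G(k;E,E')|\les\frac{\ind_{E+E'=0}}{\jb E}+\frac{T^{4\kappa}}{\jb E\jb{E'}} .\label{Ghat}
\end{gather}
The first term on the right of \eqref{Ghat} is absent for the components $C_{\alpha\alpha'}$.
\end{lemma}

\begin{proof}
The bounds \eqref{Gop} follow from \eqref{G1} and \eqref{G0}. For \eqref{Ghat}, write $G=\Gb+\Gb(\Sigma+\Sigma G\Sigma)\Gb$. The coefficients of $\Gb$ are explicit. For the second term, use $\|\Sigma+\Sigma G\Sigma\|_0\les T^{4\kappa}$ and $\|\Gb(k)e^{iE\tau}\|_{L^2}\les\jb E^{-1}$.
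\end{proof}

\subsection{Proof of Theorem \ref{THM:1}}

We assume Proposition \ref{PROP:main}. Let $N\sim\log L$, with a constant chosen below, and apply Lemma \ref{LEM:G} with $m=2N$. Put $w=\sum_{j\le N}z_*^jv^{(j)}$. By \eqref{cov}, \eqref{Gop}, \eqref{psi}, and Lemma \ref{LEM:rep},
\begin{equation}\label{wspec}
\E|w_k(\tau)|^2=n(s_*\tau,k)+O(T^{-\nu}+z_*^N),\qquad\E|v_k^{(j)}(\tau)|^2\les1\quad(j\le N).
\end{equation}
It remains to compare $w$ with the true solution $v$. We write $|\cdot|$ for Euclidean and Hilbert--Schmidt norms, and $D$ for the derivative with respect to $v(0)$.

\smallskip\noindent
$\bullet$ {\bf Step 1: the residual.}
By \eqref{Ghat}, $\E\|v^{(j)}\|^2_{H^{1/4}_\tau}\les L^2$. A polynomial $F$ of degree $d$ in standard Gaussians satisfies $\E|\nabla F|^2\le d\,\E|F|^2$, as its Hermite expansion shows. Since $\nin$ is bounded below, $\E\|Dv^{(j)}\|^2_{H^{1/4}_\tau}\les(j+1)L^2$. Hence, outside an event $\mathcal B$ of probability at most $L^{-5}$,
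\[
\|v^{(j)}\|_{L^4_\tau}+\|Dv^{(j)}\|_{L^4_\tau}\le L^4\qquad\text{for all }j\le N .
\]
The residual $f=\theta_*\cN(w)-\partial_\tau w$ is the part of degree greater than $N$ of the series $\psi(z)\cN(\sum_{j\le N}z^jv^{(j)})$, evaluated at $z_*$. Therefore, for an absolute constant $C_1$, outside $\mathcal B$,
\[
\sup_\tau(|w|+|Dw|)\le L^{C_1},\qquad\|f\|_{L^1_\tau}+\|Df\|_{L^1_\tau}\le L^{C_1}z_*^N .
\]
Here the supremum is bounded by integrating $\partial_\tau w$ and $\partial_\tau Dw$. Increasing $C_1$, we may also assume that the second derivative of $\theta_*\cN$ is at most $L^{C_1}$ within distance one of $w$. Choose $N$ so that $z_*^N\le L^{-10C_1}$.

\smallskip\noindent
$\bullet$ {\bf Step 2: the linearized flow.}
Let $\partial_\tau J=\theta_*\cN'(w)J$ with $J(0)=\mathrm{Id}$. Since $\cN$ is a Hamiltonian vector field, $J$ preserves the form $\sum_kk^{-1}h_kh'_{-k}$. Thus $|J^{-1}|\les|J|$. Differentiating the equation for $w$ with respect to $v(0)$ gives
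\[
Dw(\tau)=J(\tau)\Big(\mathrm{Id}-\int_0^\tau J^{-1}Df\,d\tau'\Big).
\]
A continuity argument now yields $|J|+|J^{-1}|\les L^{C_1}$ on $[0,1]$.

\smallskip\noindent
$\bullet$ {\bf Step 3: conclusion.}
The difference $v-w$ vanishes at $\tau=0$. As long as it has norm at most one, Duhamel's formula gives
\[
\sup|v-w|\les L^{2C_1}\big(L^{-9C_1}+L^{C_1}\sup|v-w|^2\big).
\]
Hence $|v-w|\les L^{-7C_1}$ on $[0,1]$, outside $\mathcal B$.

By conservation of mass, $\E[\ind_{\mathcal B}|v_k|^2]\le\E[\ind_{\mathcal B}|v(0)|^2]\les L^{-1}$. Finally, choose $p>2$ with $(p-1)^{3/2}z_*<1$. The Wiener chaos estimate $\|F\|_{L^p}\le(p-1)^{d/2}\|F\|_{L^2}$ \cite[Theorem I.22]{Simon} and \eqref{wspec} give $\E|w_k|^p\les1$. Hence $\E[\ind_{\mathcal B}|w_k|^2]\les L^{-c}$. Together with \eqref{wspec}, this proves Theorem \ref{THM:1}. \qed

\medskip
We prove Proposition \ref{PROP:main} by induction on $m$. It is trivial for $m=0$. \emph{For the rest of the paper, we assume \eqref{boot} up to degree $m\le C_0\log L$ and prove it up to degree $m+1$.} Each vertex carries a factor $\psi(z_\alpha)$ with no constant term. So, up to degree $m+1$, the graphs in \eqref{Dyson} involve $G$ only up to degree $m$, where Lemma \ref{LEM:G} applies. Moreover, only graphs with at most $m+1$ vertices occur.

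\section{Vertices and chains}\label{SEC:vert}

Let $\mathcal H$ be the Hilbert space of functions of one label, with the $\ell^2$-norm in $(\alpha,\sigma,k)$ and the $H^b$-norm in $\tau$. Let $F$ be a kernel with several legs and $A$ a set of its legs. We write $\|F\|_A$ for its norm as a bilinear form on $\mathcal H^{\otimes A}\times\mathcal H^{\otimes A^c}$. For $A=\emptyset$ this is the Hilbert--Schmidt norm, which dominates the others.

Suppose that $F$ is built from kernels $F_x$ joined by propagators $G_e$, and order the $F_x$ in any way. Let $A_x$ consist of the legs of $F_x$ that belong to $A$ or lead to an earlier kernel. Applying the $F_x$ one after another, each tensored with an identity, gives
\begin{equation}\label{net}
\|F\|_A\le\prod_x\|F_x\|_{A_x}\prod_e\|G_e\|_\op .
\end{equation}

\subsection{A single vertex}

\begin{lemma}\label{LEM:V}
{\rm(i)} We have $\|V\|_A\les T^{4\eta}$ if $|A|\in\{1,4\}$, $\ \|V\|_A\les T^{-\kappa/3}$ if $|A|\in\{2,3\}$, and $\|V\|_\emptyset\les T$.

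\smallskip\noindent
Now let $|A|=1$, and let $k_1,k_2$ be the frequencies of two legs outside $A$.

\smallskip\noindent
{\rm(ii)} For $\varphi\ge0$, $\ \|\varphi(k_1)^{1/2}V\|_A^2\les T^{8\eta}L^{-1}\sum_k\varphi(k)$.

\smallskip\noindent
{\rm(iii)} $\|\ind_{|k_1+k_2|\le T^{-3/4}}V\|_A\les T^{-1/10}$.

\smallskip\noindent
{\rm(iv)} If $H^b$ is replaced by $L^2$ on the leg in $A$, then {\rm(iii)} still holds, and $\|V\|_A\les T^{\kappa/2+5\eta}$.
\end{lemma}

\begin{proof}
The $d$-fold convolution of $\jb\cdot^{-2b}$ is $O(\jb\cdot^{-1+2d\eta})$. Set
\[
I_d(K,\xi)=L^{1-d}\sum_{k_1+\dots+k_d=K}\Big\langle\xi-T\sum_{j=1}^d\omega(k_j)\Big\rangle^{-1+2d\eta}\les1 .
\]
Extend the test functions by zero and take Fourier transforms in time. Apply Cauchy--Schwarz on each side, at fixed total frequency $K$ and total time frequency $\xi$. For $|A|=d\in\{1,2\}$ this gives
\begin{equation}\label{CS}
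\|V\|_A^2\les T\sup_{K\ne0,\ \xi}I_d(K,\xi)\,I_{5-d}(K,\xi).
\end{equation}
The value $K=0$ is excluded because $0\notin\Lambda$ and there is no pair. In the same way, $\|V\|_\emptyset^2\les TL\sup I_5\les T^2$. Dyadic summation of Lemma \ref{LEM:few}(ii) and (iii) gives
\begin{equation}\label{Id}
I_2\les T^{4\eta}\big(T^{-1/2}+(T|K|)^{-1}\big),\qquad I_3\les T^{7\eta}L^{-1},\qquad I_4\les T^{9\eta}L^{-1}.
\end{equation}

Let $d=1$. If $|\xi-T\omega(K)|\le E_0T/2$, then Lemma \ref{LEM:five}(ii) gives $I_4\les T^{-1+8\eta}$. Otherwise $I_1\les T^{-1+2\eta}$, and we use $I_4\les1$. Both bounds on $I_4$ hold for each fixed $k_1$ before averaging over it. This proves the first bound in (i), and also (ii).

Let $d=2$, and fix a small constant $c>0$. If $|K|\ge c$, then \eqref{Id} gives $TI_2I_3\les T^{-1/2+\kappa+11\eta}$. If $L^{-1}\le|K|<c$, the sum of the $\omega(k_j)$ has modulus at most $c_0/3$ in $I_2$ and at least $c_0$ in $I_3$. So either $I_2\les T^{-1+4\eta}$ or $I_3\les T^{-1+6\eta}$. Bounding the other factor by \eqref{Id}, we find $TI_2I_3\les T^{11\eta}L/T\les T^{-2\kappa/3}$. Since $\|V\|_A=\|V\|_{A^c}$, this proves (i).

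In (iii) we have $|k_3+k_4|\gtrsim1$. Summing first over $k_3$ by Lemma \ref{LEM:few}(ii) shows that the restricted $I_4$ is $O(T^{-3/4}T^{-1/2+8\eta})$ for every $\xi$. For (iv), replace $I_1$ by $1$ in \eqref{CS} and use \eqref{Id}.
\end{proof}

\subsection{Triple edges}

A \emph{rung} consists of two vertices joined by three edges. It has four legs. A \emph{chain} of length $r$ is a sequence of $r$ rungs in which consecutive rungs are joined by two edges. It has two legs at each end. A chain need not be small in $T$, so we must bound it without losing $T^{O(\eta)}$ at each rung.

\begin{lemma}\label{LEM:fix}
Freeze the times $\tau,\tau'$ of two vertices joined by three propagators $G^0$.

\smallskip\noindent
{\rm(i)} Take one leg of each vertex as input and the other as output. The resulting operator on $\ell^2(\Lambda^2)$ has norm $\les T\jb{T(\tau-\tau')}^{-6/5}$.

\smallskip\noindent
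{\rm(ii)} The map $F(\,\cdot\,;\tau,\tau')\mapsto\cM[F,G^0,G^0,G^0](\,\cdot\,;\tau,\tau')$ obeys the same bound on $\ell^2(\Lambda)$.
\end{lemma}

\begin{proof}
First ignore the factors $\ind_{\text{no pair}}$. Up to bounded Fourier multipliers on the input and output, the operator is a finite sum of multiplications in physical space by
\[
T\prod_{j=1}^3\Big(L^{-1}\sum_ka_j(k)e^{i(kx+T(\tau-\tau')\omega(k))}\Big),\qquad\|a_j\|_{C^\beta}\les1 .
\]
In (i), $x$ is the difference of the two positions. The bound follows from Lemma \ref{LEM:few}(iv).

Now expand $\ind_{\text{no pair}}=\prod_{i<j}(1-\ind_{k_i+k_j=0})$, and write $\ind_{k_i+k_j=0}$ as the average of $e^{iy(k_i+k_j)}$ over $y\in\T_L$. These characters only translate the three factors, the input, and the output. So the bound persists.
\end{proof}

\begin{lemma}\label{LEM:chain}
Fix $\varepsilon_0>0$ and let $L$ be large. Every chain $Q$ of length $r$ with propagators $G$ satisfies the following, with constants depending on $\varepsilon_0$ but not on $r$.

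\smallskip\noindent
{\rm(i)} $\|Q\|_A\les\varepsilon_0^r$ if $|A|=2$, and $\|Q\|_\emptyset\les T\varepsilon_0^r$.

\smallskip\noindent
{\rm(ii)} $\|Q\|_A\les T^{-\kappa/4}\varepsilon_0^r$ if $|A|\in\{1,3\}$, or if $r\ge2$ and $A$ consists of one leg from each end.

\smallskip\noindent
{\rm(iii)} $\|\ind_{|K|>T^{-3/4}}Q\|_A\les T^{-\kappa/4}\varepsilon_0^r$ if $|A|=2$, where $K$ is the total frequency of $A$.
\end{lemma}

\begin{proof}
$\bullet$ {\bf Step 1:} $A$ consists of the two legs at one end. (For $r=1$, this means any two legs.)

If both input legs of a rung lie on the same vertex, then \eqref{net} and Lemma \ref{LEM:V} bound it by $T^{-2\kappa/3}$. Every other rung differs by $O(T^{8\eta-\nu})$ from the rung with propagators $G^0$.

Consider a chain $Q^0$ of rungs of the second kind, with $G^0$ on all edges. Let $\tau_i,\tau_i'$ be the times of the $i$th rung. By Lemma \ref{LEM:fix}(i),
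\[
|Q^0(F,F')|\le C^r\int\|F(\tau_1,\tau_1')\|_{\ell^2}\|F'(\tau_r,\tau_r')\|_{\ell^2}\prod_{i=1}^rT\jb{T(\tau_i-\tau_i')}^{-6/5}d\tau_id\tau_i' ,
\]
where we integrate over the times allowed by causality. Let $y_i=\max(\tau_i,\tau_i')$. For $1<i<r$, the stem of the later vertex of the $i$th rung leads to a still later vertex, so $y_i<\max(y_{i-1},y_{i+1})$. Thus the sequence $(y_i)$ first decreases and then increases. For $r\ge2$, the admissible $(y_2,\dots,y_{r-1})$ have volume at most $2^r/(r-2)!$. Since $b>\frac14$, we also have the trace bound
\[
\sup_h\|F(\tau,\tau-h)\|_{L^2_\tau\ell^2}\les\|F\|_{\mathcal H\otimes\mathcal H}.
\]
Integrating first in the $y_i$ and then in the differences $\tau_i-\tau_i'$ gives $\|Q^0\|_A\le C^r/r!$.

In particular, every rung has bounded norm. By telescoping and \eqref{Gop}, any chain satisfies $\|Q\|_A\le C^r(1/r!+T^{-\nu/2})$. Choose $r_0$, and then $L$, so that for $r=r_0$ this bound times $\|G\|_\op^2$ is at most $\varepsilon_0^{r_0}$. Cutting $Q$ into pieces of length $r_0$ gives $\|Q\|_A\les\varepsilon_0^r$.

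\smallskip\noindent
$\bullet$ {\bf Step 2:} proof of (i) and (ii).

By \eqref{net} and Lemma \ref{LEM:V}, a rung has norm $\les T^{4\eta-\kappa/3}$ if $|A|\in\{1,3\}$, and Hilbert--Schmidt norm $\les T$. Apply these bounds to one or both end rungs, and Step 1 to the rest of the chain.

\smallskip\noindent
$\bullet$ {\bf Step 3:} proof of (iii).

By Steps 1 and 2, it suffices to treat one rung. Expand its three propagators in Fourier series. By \eqref{Ghat}, the terms with $\max(|E|,|E'|)>T^{1/\eta}$ have total norm $O(T^{4\kappa-1})$ in $\|\cdot\|_\op$, so they are negligible. The products of the remaining coefficients, each maximized over $k$, sum to $O(T^{13\kappa})$.

We may therefore assume that the propagators are bounded functions of frequency, and that their product depends on time through $e^{i(E\tau+E'\tau')}$. Insert a factor $\chi(\tau-\tau')$, where $\chi\in C_c^\infty$ equals $1$ on $[-1,1]$, and take Fourier transforms in time. Let $q_j$ be the frequencies of the four legs, and $\xi_j$ their time frequencies shifted by $T\omega(q_j)$. Let legs $1$ and $2$ lie on the first vertex. The kernel of the rung is bounded by
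\[
TL^{-1}\,\ind_{\sum q_j=0}\ \boldsymbol\delta\Big(\sum_j\xi_j+E+E'\Big)\cdot L^{-2}\!\!\sum_{k_1+k_2+k_3=-q_1-q_2}\Big\langle\xi_1+\xi_2+E+T\sum_{j=1}^3\omega(k_j)\Big\rangle^{-2}.
\]
The last factor is $O(L^{-1}\log L)$ by Lemma \ref{LEM:few}(iii). Cauchy--Schwarz, as in \eqref{CS}, and \eqref{Id} now bound the restricted rung by
\[
T^{13\kappa}\cdot TL^{-1}\log L\cdot\sup_{|K|>T^{-3/4}}I_2\les T^{15\kappa-1/4}.\qedhere
\]
\end{proof}

\section{Orderings of skeleton graphs}\label{SEC:ord}

\subsection{Reduced graphs}

Let $\mathfrak g$ be a skeleton graph other than the melon, and consider its rungs that avoid $\vs$ and $\vt$. They are disjoint. By $3$-edge-connectivity, $\mathfrak g$ has no quadruple edge and two rungs are joined by at most two edges. So these rungs form disjoint maximal chains. Contract each maximal chain to a \emph{chain vertex} of degree four. Call the remaining vertices, other than $\vs$ and $\vt$, \emph{plain}. The resulting \emph{reduced graph} $\sH$ has $|\sH|\ge3$ vertices and the following properties.

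\begin{itemize}
\item[(a)] There are no loops and no quadruple edges. Two plain vertices are joined by at most two edges.
\item[(b)] After the external legs are joined, there is no cut vertex. Indeed, the graph is still $3$-edge-connected and all degrees are less than six.
\item[(c)] If two chain vertices are joined by two edges, then in at least one of the two chains these edges are attached to different rungs. This is maximality.
\end{itemize}

\begin{definition}
Given an ordering of $\sH$, the \emph{in-degree} of a vertex is its number of edges to earlier vertices. A vertex other than $\vs,\vt$ is a \emph{sink} if it has no later neighbour. The ordering is \emph{admissible} if every vertex other than $\vs,\vt$ has an earlier neighbour. A plain vertex is \emph{good} if its in-degree is $2$ or $3$. A chain vertex is \emph{good} if its in-degree is $1$ or $3$, or if its in-degree is $2$ and both edges come from the same vertex. We write $g$ for the number of good vertices and $q$ for the number of sinks.
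\end{definition}

\begin{proposition}\label{PROP:order}
For every $P\geq 1$ there is $\varepsilon_P\in(0,1]$ such that every reduced graph has an admissible ordering with $g-Pq\ge\varepsilon_P|\sH|$.
\end{proposition}

We first use this to sum the graphs. Take $P=12/\kappa$ and $\nu_0=\kappa\varepsilon_P/12$.

\begin{lemma}\label{LEM:rest}
We have $\|\Sigma-\cM[G]\|_b\le T^{-\nu_0}$ and $\|\Sigma-\cM[G]\|_0\le T^\kappa$.
\end{lemma}

\begin{proof}
Insert unit test functions into the external legs. By Lemma \ref{LEM:V}(i), $\vs$ and $\vt$ become kernels of Hilbert--Schmidt norm $O(T^{4\eta})$. Apply \eqref{net} to $\sH$, with the ordering of Proposition \ref{PROP:order}. A chain of length $r$ contributes a factor $\varepsilon_0^r$. Apart from this, each sink costs $O(T)$ and every other vertex costs $O(T^{4\eta})$.

Call a vertex \emph{small} if Lemma \ref{LEM:V}(i) or Lemma \ref{LEM:chain}(ii) gives it a factor $T^{-\kappa/4}$. A good vertex $x$ that is not small is a chain vertex whose two incoming edges come from one vertex $y$. If $y$ is a chain vertex, then either its in-degree is $1$, or these are its only outgoing edges. In both cases $y$ is small, in the second by (c). If $y$ is plain with in-degree at least $2$, it is again small.

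Otherwise $y$ is $\vs$, $\vt$, or plain with in-degree $1$. For each such $y$ choose one such $x$, and split according to whether the total frequency of the two edges exceeds $T^{-3/4}$ in modulus. Then Lemma \ref{LEM:chain}(iii) or Lemma \ref{LEM:V}(iii) gives a factor $T^{-\kappa/4}$.

Each $y$ serves at most two vertices $x$, so we gain at least $g/3$ factors $T^{-\kappa/4}$. If the chains have lengths $r_i$, the graph is therefore bounded by
\[
(CT^{4\eta})^{|\sH|}\,T^{q-\kappa g/12}\prod_i\varepsilon_0^{r_i}\le(CT^{4\eta-\nu_0})^{|\sH|}\prod_i\varepsilon_0^{r_i}.
\]
A chain vertex can be replaced by a chain of length $r$ in at most $C_2^r$ ways, with $C_2$ absolute. Take $\varepsilon_0=1/(2C_2)$, so that the sums over the $r_i$ converge. There are at most $(Cl)^{3l}$ reduced graphs with $l$ vertices, and $3\le l\le m+1\les\log T$. The total is at most
\[
\sum_{l\ge3}\big(C(\log T)^3\,T^{4\eta-\nu_0}\big)^l\le T^{-2\nu_0}.
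\]
For test functions in $L^2$, Lemma \ref{LEM:V}(iv) adds a factor $O(T^{\kappa+2\eta})$.
\end{proof}

\subsection{One good vertex}

We construct orderings by placing vertices one at a time. The set already placed is denoted by $\sS$. Call a plain vertex of in-degree $1$ a \emph{splitting} vertex.

\begin{lemma}\label{LEM:one}
Let $\sS\ne\emptyset$ and $y\notin\sS$. Let $X\not\ni y$ be a set of unplaced plain and chain vertices such that $X\cup\{y\}$ is connected and all neighbours of $X$ lie in $\sS\cup X\cup\{y\}$. Then $X$ can be placed after $\sS$ and before $y$ so that
\begin{itemize}
\item every vertex of $X$ has an earlier and a later neighbour, and
\item $X$ contains a good vertex, or else contains no splitting vertex.
\end{itemize}
\end{lemma}

\begin{proof}
By (b), some $x\in X$ is adjacent to $\sS$. Choose it to minimize the size of the set $Z$ that its removal separates from $y$ in $X\cup\{y\}$. If $Z\ne\emptyset$, then by (b) some vertex of $Z$ is adjacent to $\sS$, and that vertex separates a smaller set. So $Z=\emptyset$. Place $x$ and repeat. This gives the first property.

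Suppose that $X$ has no good vertex but has a splitting vertex, and let $x$ be the last one. By (a), its earliest later neighbour $x'$ lies in $X$. Then $x'$ is either plain with in-degree $4$ and joined to $x$ by one or two edges, or a chain vertex with in-degree $2$ and joined to $x$ by one edge. Move $x$ to just after $x'$. Only the edges between them are reversed, and both vertices become good.
\end{proof}

\subsection{Many good vertices}

For an unplaced vertex $x$, let $c(x)$ be its current number of edges to $\sS$. Call $x$ \emph{fresh} if it is plain with $c(x)\le1$, or a chain vertex with $c(x)=0$. Give $x$ the weight
\[
3\ \ \text{(plain, $c(x)=0$)},\qquad6-2c(x)\ \ \text{(plain, $c(x)\ge1$)},\qquad-2c(x)\ \ \text{(chain vertex)}.
\]
Let $\Psi(X)$ be the total weight of a set $X$. Each new edge to $\sS$ lowers a weight by at most $2$. When a vertex with an earlier neighbour is placed, the total weight of the unplaced vertices changes as follows.

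\begin{itemize}
\item[(W1)] It drops by at most $12$.
\item[(W2)] It does not drop if the vertex is plain with in-degree $4$, or a chain vertex with in-degree $2$.
\item[(W3)] It is unchanged if the vertex is splitting and its four outgoing edges reach distinct plain vertices that had $c=0$.
\end{itemize}

\begin{lemma}\label{LEM:many}
For every $P\ge1$ there is $\varepsilon>0$ with the following property. If $\vs,\vt\in\sS$ and $X$ is a component of $\sH\setminus\sS$, then $X$ can be placed admissibly so that
\[
\mathrm{val}(X):=g_X-P(q_X-1)\ge\varepsilon\Psi(X),
\]
where $g_X$ and $q_X$ count the good vertices and the sinks in $X$.
\end{lemma}

\begin{proof}
Let $\phi(y)=\min\big(P+2,\frac14\log\max(1,y/100)\big)$. Choose $y_0$ with $\phi(y_0-6)=P+2$, and set
\[
\varepsilon=(64+4y_0)^{-1},\qquad f(y)=\varepsilon\max(y,0)+\phi(y).
\]
We prove the stronger bound $\mathrm{val}(X)\ge f(\Psi)$, where $\Psi=\Psi(X)$, by induction on $|X|$. If $|X|=1$, then $\Psi<0$ and $\mathrm{val}(X)=0$. Let $|X|\ge2$.

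\smallskip\noindent
\emph{Opening move.} We make this move only if all vertices of $X$ are fresh. As in the proof of Lemma \ref{LEM:one}, some vertex adjacent to $\sS$ does not disconnect $X$. Place it; it is splitting. If all remaining vertices are still fresh, then (W3) and the induction hypothesis finish the proof. Otherwise we continue, and note that by (a),
\begin{equation}\label{ripe}
\text{every remaining vertex is fresh, or would be good if it were placed next.}
\end{equation}

\noindent
\emph{Main move.} Choose a remaining vertex $x$ that is not fresh. It has at most three edges to unplaced vertices. Removing it leaves components $X_1,\dots,X_l$, with $1\le l\le3$, whose current weights we order as $y_1\ge\dots\ge y_l$. The weight of $x$ is at most $2$, so (W1) gives
\begin{equation}\label{wsum}
\Psi\le14+y_1+\dots+y_l .
\end{equation}
For $i\ge2$, call $X_i$ \emph{heavy} if $y_i\ge y_0$ and \emph{light} otherwise. Place the light components by Lemma \ref{LEM:one}, and then place $x$. Finally place $X_1$ and the heavy components by the induction hypothesis; their weights are then at least $y_i-6$. Let $g_0$ be the number of good vertices among $x$ and the light components. None of these vertices is a sink.

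\smallskip\noindent
$\bullet$ {\bf Case 1:} $g_0=0$ and no component is heavy.

By Lemma \ref{LEM:one}, the light components contain no splitting vertex, and $x$ is not splitting. So all these vertices are of the types in (W2). In particular, the first of them was not fresh and is not good. By \eqref{ripe}, there was no opening move. Thus the weight of $X_1$, when its turn comes, is at least $\Psi$. Hence $\mathrm{val}(X)=\mathrm{val}(X_1)\ge f(\Psi)$.

\smallskip\noindent
$\bullet$ {\bf Case 2:} $g_0\ge1$, or some component is heavy.

Each heavy component contributes at least $f(y_i-6)-P=\varepsilon(y_i-6)+2$. By \eqref{wsum},
\[
\mathrm{val}(X)\ge1+\phi(y_1-6)+\varepsilon\max(\Psi-32-2y_0,0)\ge\tfrac12+\phi(y_1-6)+\varepsilon\max(\Psi,0).
\]
If $\Psi\le100$, then $\phi(\Psi)=0$. Otherwise \eqref{wsum} gives $y_1-6\ge\Psi/5$, so $\phi(\Psi)\le\phi(y_1-6)+\frac14\log5$. In both cases $\mathrm{val}(X)\ge f(\Psi)$.
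\end{proof}

\begin{proof}[Proof of Proposition \ref{PROP:order}]
First apply Lemma \ref{LEM:one} with $\sS=\{\vs\}$ and $y=\vt$. All incoming edges of the second vertex come from $\vs$, so by (a) it is good or splitting. We obtain an admissible ordering with $q=0$ and $g\ge1$.

Next let $p$ be the number of plain vertices, and place $\vs,\vt$ first. At most eight components remain, and their total weight is at least $3p-16$. Apply Lemma \ref{LEM:many} with $2P$ in place of $P$. It shows that an admissible ordering which starts with $\vs,\vt$ and maximizes $g-2Pq$ satisfies
\begin{equation}\label{opt}
g-2Pq\ge3\varepsilon p-C_P .
\end{equation}

In this ordering, call a chain vertex \emph{bad} if it is neither good nor a sink. Let $x$ be bad and let $x'$ be its latest earlier neighbour. If $x'$ were bad, moving $x$ to just before $x'$ would reverse a single edge and make both vertices good. This contradicts maximality. So $x'$ is $\vs$, $\vt$, plain, or good, and there are at most $8+4p+3g$ bad vertices. Since $q\le g+C_P$ by \eqref{opt}, we get $|\sH|\les p+g+C_P$. On the other hand, \eqref{opt} gives $g-Pq\ge\frac12g+\varepsilon p-C_P$. Hence $g-Pq\ge\varepsilon'|\sH|-C'$, with $\varepsilon',C'>0$ depending only on $P$.

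The better of the two orderings has $g-Pq\ge\max(1,\varepsilon'|\sH|-C')\ge\varepsilon'|\sH|/(1+C')$.
\end{proof}

\section{The melon}\label{SEC:mel}

By \eqref{net} and Lemma \ref{LEM:V},
\begin{equation}\label{Mbd}
\|\cM[G_1,\dots,G_4]\|_b\les T^{8\eta}\prod_j\|G_j\|_\op,\qquad\|\cM[G_1,\dots,G_4]\|_0\les T^{\kappa+10\eta}\prod_j\|G_j\|_\op .
\end{equation}
By Lemma \ref{LEM:V}(ii), the factor $\|G_1\|_\op$ in the first bound may be replaced by the average $L^{-1}\sum_k\|G_1(k)\|_{H^{-b}\to H^b}$.

\begin{lemma}\label{LEM:Markov}
We have $\|\cM[G^0]-\Sigma^0\|_b\les T^{-c_1/10}$.
\end{lemma}

\begin{proof}
Let $E_*=T^{c_1/3}$, and test \eqref{melon} against $e^{i(E\tau+E'\tau')}$ with $|E|,|E'|\le E_*$. For fixed $\tau'$, the region $\tau>\tau'$ contributes a bounded multiple of
\[
\int_{\tau'}^1e^{iE\tau}\,T\,(\partial_t\mathcal F_t)\big|_{t=T(\tau-\tau')}[a(\tau)]\,d\tau,
\]
where each $a_j(\tau)$ is $C^1$ in $\tau$ with values in $C^\beta$. Integrate by parts, using the primitive $\mathcal F_t-\cD$. By Lemma \ref{LEM:five}(iii), the result is
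\[
e^{iE\tau'}\cD[a(\tau')]+O\big(\jb{T(1-\tau')}^{-c_1}+E_*T^{-c_1}\big).
\]
The region $\tau<\tau'$ occurs only in the stem--stem component. It gives the same expression with the sign of $\Omega$ reversed, and the two main terms add up to $2e^{iE\tau'}\cD_0[a(\tau')]$. In view of \eqref{PiGa}, the main terms are exactly the matrix elements of $\Sigma^0$.

So, on time frequencies at most $E_*$, the difference $\cM[G^0]-\Sigma^0$ has norm $O(E_*^2T^{-c_1})$. By \eqref{Mbd}, the higher frequencies contribute $O(T^{2\kappa}E_*^{-b})$. Since $\kappa\le c_1/100$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PROP:main}]
The bound $\|\Sigma\|_0\le T^{2\kappa}$ follows from \eqref{Mbd} and Lemma \ref{LEM:rest}.

Let $\cL G^1=4\cM[G^1,G^0,G^0,G^0]$ and $\varepsilon_1=T^{8\eta-2\nu}$. We bound the terms of $\cM[G]$ with at least two factors $G^1$ by \eqref{Mbd} and \eqref{Gop}. With Lemmas \ref{LEM:rest} and \ref{LEM:Markov}, this gives
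\begin{equation}\label{lin}
\|\Sigma^1-\cL G^1\|_b\les\varepsilon_1 .
\end{equation}
The estimate \eqref{Mbd} loses too much on the linear term, so we first bound $G^1$ on average over $k$. Let $\|\cdot\|_2$ be the $\ell^2(\Lambda)$-norm with weight $L^{-1}$, and put
\[
e(y)=\sup_{\tau,\tau'\le y}\|G^1(\,\cdot\,;\tau,\tau')\|_2 .
\]
By \eqref{G1}, \eqref{G0}, \eqref{lin}, and the induction hypothesis,
\[
\|G^1-G^0(\cL G^1)G^0\|_\infty\les\varepsilon_1 .
\]
By causality, the value of $G^0(\cL G^1)G^0$ at times $\tau,\tau'\le y$ involves $\cL G^1$ only at times up to $y$. Lemma \ref{LEM:fix}(ii) therefore gives
\[
e(y)\les\varepsilon_1+\int_0^ye(y')\,dy' .
\]
By Gronwall's inequality, $e(1)\les\varepsilon_1$.

Since $H^b\subset L^4$, any kernel $F$ satisfies $\|F\|_{H^b\to H^{-b}}\les\int\|F(\tau,\tau-h)\|_{L^2_\tau}\,dh$. Minkowski's inequality and Lemma \ref{LEM:fix}(ii) then give
\[
\Big\|\,\|\cL G^1(k)\|_{H^b\to H^{-b}}\Big\|_2\les e(1)\les\varepsilon_1 .
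\]
By \eqref{lin} the same holds for $\Sigma^1$. Since $G^1=G^0\Sigma^1G$, it follows that
\[
L^{-1}\sum_k\|G^1(k)\|_{H^{-b}\to H^b}\les\varepsilon_1
\]
up to degree $m$. The averaged form of \eqref{Mbd} now yields $\|\cL G^1\|_b\les T^{8\eta}\varepsilon_1$ up to degree $m+1$. Returning to \eqref{lin},
\[
\|\Sigma^1\|_b\les T^{16\eta-2\nu}.
\]
This is at most $T^{-\nu}$ once $L$ exceeds a threshold independent of $m$. The induction is complete.
\end{proof}

\end{document}
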